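\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\ii}{\mathrm i}
\newcommand{\II}{\mathrm{II}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
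\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bj}{\mathbf j}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\sd}{\mathsf d}
\allowdisplaybreaks[1]
\title[Stable abelian Higgs fields that are not vortices]{Stable Abelian Yang--Mills--Higgs Fields\\That Are Not Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge7$ we construct a stable entire solution of the self-dual abelian Yang--Mills--Higgs equations that has Euclidean energy growth and is not a vortex. Thus the classification proved by Badran in dimensions three and four does not hold in all dimensions. In $\R^7$ the solution is strictly stable on the gauge quotient, and its zero set is asymptotic to a moving family of complex quadrics.
\end{abstract}
\maketitle

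\section{Introduction}

Let $D=d-\ii A$ be a unitary connection on the trivial Hermitian line bundle over $\R^n$, with curvature $F=dA$, and let $u$ be a section. We write $U=(A,u)$ and study the energy
\begin{equation}\label{eq:energy}
 E(U)=\frac12\int\bigl(\abs F^2+\abs{Du}^2+h^2\bigr),
 \qquad h=\frac{1-\abs u^2}2 .
\end{equation}
The usual scale parameter has been removed by a dilation. A \emph{solution} is a critical point under compactly supported variations, and it is \emph{stable} if its second variation is nonnegative on them. It has \emph{Euclidean energy growth} if its energy in the ball $B_R$ is at most $CR^{n-2}$ for $R\ge1$. We prove that, for $n\ge7$, these two properties do not force the first-order vortex equations.

On $\C^m$, with K\"ahler form $\omega_0$, the vortex equations are
\begin{equation}\label{eq:vortex}
 \bar\partial_Au=0,\qquad F^{0,2}=0,\qquad \ip F{\omega_0}=h .
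\end{equation}
Their solutions minimize the energy \cite{JaffeTaubes,Bradlow}. We call a pair on $\R^n$ a \emph{vortex} if, up to gauge and an isometry $\R^n\cong\C^m\times\R^{n-2m}$, it is the pullback of a solution of \eqref{eq:vortex}. The vacuum is the case $m=0$.

Whether a stable solution has to be a vortex is a central question about this model. In the plane, Taubes showed that finite energy alone is enough \cite{Taubes}. Cheng obtained the vortex equations from stability on $\Sph^2$ and $\mathbb T^2$ \cite{Cheng2021}. On round spheres of higher dimension the only stable solution is the vacuum. This is due to Cheng for $n\ge4$ \cite{Cheng2020} and to Jin for $n=3$ \cite{Jin}; see \cite{HanJinWen} for non-abelian groups. In Euclidean space the strongest result is that of Badran \cite{Badran}: for $n=3$ and $n=4$, every stable solution with Euclidean energy growth is a vortex. This is the counterpart of Micallef's theorem on stable minimal surfaces in $\R^4$ \cite{Micallef}. The stable solutions constructed in $\R^4$ by Liu--Wei--Ye \cite{LiuWeiYe} concentrate along complex curves.

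Critical points of bounded energy concentrate on stationary varifolds of codimension two \cite{PigatiStern}. Entire stable solutions are the local models for this concentration, so their classification bears directly on the regularity of the limit. In dimension three, Badran--Guaraco--Halavati \cite{BGH} used the test pairs of \cite{Badran} to show that stable limits are unions of geodesics.

The argument of \cite{Badran} produces a cutoff error of order $R^{n-4}$, and it stops at $n=4$. By analogy with the stable Allen--Cahn solutions of Pacard--Wei \cite{PacardWei}, one could look for a counterexample near a stable minimal hypersurface of a hyperplane. Stable hypersurface cones first occur in $\R^8$ \cite{Simons}, so that route begins at $n=9$. We use a different mechanism, which belongs to codimension two and works in $\R^7$.

Write $z\cdot z=z_1^2+z_2^2+z_3^2$ on $\C^3$, and for large $\Lambda$ set
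\begin{equation}\label{eq:Sigma}
 \Sigma=\{(z,t)\in\C^3\times\R:\ z\cdot z=t+\ii\Lambda\}.
\end{equation}
Each slice $t=\mathrm{const}$ is a complex quadric. It is stable, but only marginally: on rotation-invariant normal fields its second variation is comparable to the Dirichlet energy of $\R^2$. The variable $t$ turns this into the Dirichlet energy of $\R^3$, where Hardy's inequality holds. That inequality absorbs the negative terms created by the motion of the slices, and also the errors made in replacing $\Sigma$ by a vortex sheet.

The idea of letting a first-order solution drift through its moduli space goes back to Manton \cite{Manton}. Our construction is a Lyapunov--Schmidt reduction, as in the work of Brendle \cite{Brendle} and Badran--del Pino \cite{BadranDelPino}. The second variation is computed through inner variations; compare \cite{MarxKuo}. Two features of $\Sigma$ require a new linear theory. Its tangent cone at infinity is singular along the $t$-axis, and near that axis its curvature decays only like $\abs t^{-1/2}$.

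\begin{theorem}\label{thm:main}
For every $n\ge7$ there is a smooth stable solution on $\R^n$ that has Euclidean energy growth and is not a vortex.
\end{theorem}

To our knowledge, no such solution was known in any dimension. The theorem follows from a more precise statement in $\R^7$. For a variation $\eta=(a,w)$, let $Q_U(\eta)$ be the second variation, and put $G_U\eta=d^*a+\ip{\ii u}w$. The condition $G_U\eta=0$ says that $\eta$ is orthogonal to the gauge directions.

\begin{theorem}\label{thm:seven}
There are $b,c,C>0$ such that, for every sufficiently large $\Lambda$, there is a smooth solution $U=(A,u)$ on $\R^7$ with the following properties.
\begin{itemize}
\item The zero set of $u$ is a smooth normal graph over $\Sigma$ of height at most $C\abs z^{-1/4}$. It is not invariant under translation along any line.
\item The energy density is at most $Ce^{-b\operatorname{dist}(x,\Sigma)}$, and $U$ has Euclidean energy growth.
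\item $U$ is stable. Every $\eta\in H^1$ with $G_U\eta=0$ satisfies
\[
 Q_U(\eta)\ge c\int_{\R^7}\frac{\abs\eta^2}{1+\abs x^2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
Together with \cite{Badran}, this leaves only $n=5$ and $n=6$ undecided. Our construction does not reach them, because the Hardy inequality is lost if one drops $t$ or replaces $\C^3$ by $\C^2$. We also do not know whether our solutions minimize the energy.
\end{remark}

\noindent\textbf{Organization Of The Paper:} Section~\ref{sec:variation} collects the variational formulas and the properties of the flat vortex sheet. Section~\ref{sec:surface} treats the second variation of area on $\Sigma$. An approximate solution is defined in Section~\ref{sec:approx} and corrected in Section~\ref{sec:exact}. Section~\ref{sec:stability} proves stability and both theorems. Two linear estimates are proved in Appendix~\ref{app:linear}.

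\section{First and second variation of energy}\label{sec:variation}

Inner products of complex quantities are real. We write $\delta=d^*$ and $\Delta=d\delta+\delta d$, and $(\cdot,\cdot)$ is the $L^2$ product. Derivatives of sections, including those in Sobolev and H\"older norms, are covariant.

\subsection{The Field Equations}

Let $E_g$ be the energy \eqref{eq:energy} computed in a metric $g$. Its gradient is
\[
 S_g(U)=\bigl(\delta F-\ip{Du}{\ii u},\ D^*Du-hu\bigr).
\]
We omit $g$ when it is the Euclidean metric $g_0$. The gauge directions are $T_U\gamma=(d\gamma,\ii u\gamma)$, the adjoint of $T_U$ is $G_U$, and
\begin{equation}\label{eq:gauge}
 G_US_g(U)=0,\qquad G_UT_U=\Delta+\abs u^2 .
\end{equation}
Here $G_U$ and $\Delta$ are taken in the metric $g$. At any pair $U$, the operator $L_U=S'(U)+T_UG_U$ is
\begin{equation}\label{eq:L}
 L_U(a,w)=\bigl(\Delta a+\abs u^2a+2\ip{\ii Du}w,\ \
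 D^*Dw+(\abs u^2-h)w+2\ii D_{a^\sharp}u\bigr);
\end{equation}
see the computation in \cite[Section~2]{Jin}. Its quadratic form is
\[
 \widehat Q_U(\eta)=Q_U(\eta)+\norm{G_U\eta}_2^2 .
\]

\begin{lemma}\label{lem:gauge}
Let $U$ be a solution on $\R^n$ with $u$ and $Du$ bounded. If $\widehat Q_U\ge0$ on compactly supported variations, then $U$ is stable.
\end{lemma}

\begin{proof}
By density, $\widehat Q_U\ge0$ on $H^1$. Given a smooth compactly supported $\eta$, put $\gamma_\lambda=(\Delta+\abs u^2+\lambda)^{-1}G_U\eta\in H^2$ for $\lambda>0$. Gauge directions lie in the radical of $Q_U$, and $G_U(\eta-T_U\gamma_\lambda)=\lambda\gamma_\lambda$. Hence
\[
 Q_U(\eta)=Q_U(\eta-T_U\gamma_\lambda)\ge-\norm{\lambda\gamma_\lambda}_2^2 .
\]
The operator $\Delta+\abs u^2$ is nonnegative and injective on $L^2$. By the spectral theorem, the right-hand side tends to zero with $\lambda$.
\end{proof}

\subsection{Inner Variations}

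For a vector field $Y$ put $\cL_YU=(\iota_YF,D_Yu)$. This differs from the Lie derivative of $U$ by a gauge direction. In any metric, integration by parts gives
\begin{equation}\label{eq:GL}
 G_U\cL_YU=\ip F{dY^\flat}-\ip{\delta F-\ip{Du}{\ii u}}{Y^\flat}.
\end{equation}
Let $\Psi_\lambda$ be compactly supported diffeomorphisms with $\Psi_0=\mathrm{id}$ and initial velocity $Y$. Since $E_{\Psi^*g}(U)=E_g(\Psi_*U)$,
\begin{equation}\label{eq:inner1}
 \frac d{d\lambda}\Big|_{\lambda=0}E_{\Psi_\lambda^*g}(U)=-\bigl(S_g(U),\cL_YU\bigr)_g .
\end{equation}
Here and below, energies are computed on a ball containing the supports of the variations. For a vector field $X$ with $\abs{\nabla X}\le1/2$, let $g_X=(\mathrm{id}+X)^*g_0$. If $U$ is a smooth solution for $g_0$, and $X,\eta$ are smooth with compact support, the same invariance gives
\begin{equation}\label{eq:inner2}
 E_{g_{\lambda X}}(U+\mu\eta)
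 =E(U)+\tfrac12Q_U(\mu\eta-\lambda\cL_XU)+o(\lambda^2+\mu^2).
\end{equation}
The density of $E_{g_X}(U)$ with respect to Lebesgue measure has the form
\begin{equation}\label{eq:density}
 \mathfrak e(\nabla X,\bu),\qquad \bu=(F,Du,h),
\end{equation}
where $\mathfrak e$ is smooth in its first argument and is a quadratic form in its second.

\subsection{The Flat Vortex Sheet}

Let $U_*$ be the degree-one vortex on $\R^2$. With $y=\abs ye^{\ii\theta}$,
\[
 u_*=f_1(\abs y)e^{\ii\theta},\qquad A_*=f_2(\abs y)\,d\theta,\qquad
 D_1u_*+\ii D_2u_*=0,\qquad F_{12}=h .
\]
We use the following classical facts \cite{JaffeTaubes}. The only zero of $u_*$ is a nondegenerate zero at the origin. The functions $1-f_1$, $1-f_2$ and all their derivatives are $O(e^{-\abs y/2})$. The function $e_*=F_{12}^2+\abs{Du_*}^2+h^2$ is radial and has integral $2\pi$.

We also use the nondegeneracy of this vortex \cite{Stuart,GustafsonSigal}. The planar operator $L_{U_*}$ is nonnegative, its kernel is spanned by $Z_j=\cL_{\partial_j}U_*$ for $j=1,2$, and it has a positive lower bound on the orthogonal complement of the kernel. The vortex equations give $(Z_j,Z_k)=\pi\delta_{jk}$.

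Now regard $U_*$ as a solution on $\R^5\times\R^2\ni(s,y)$, with the flat metric $g_*$. Let $L_*$ be its operator \eqref{eq:L}. Let $\Pi_*$ be the orthogonal projection onto the span of $Z_1,Z_2$ in each plane $s=\mathrm{const}$. Greek indices refer to $\R^5$ and Latin indices to $\R^2$.

\begin{lemma}\label{lem:flat}
The operator $L_*$ commutes with $\Pi_*$, and
\begin{equation}\label{eq:flat-coercive}
 (L_*\eta,\eta)+\norm{\Pi_*\eta}_2^2\ge c\norm\eta_{H^1}^2 .
\end{equation}
Let $\beta$ be an $\R^2$-valued one-form and $B$ a symmetric two-tensor on $\R^5$, and put $k=2\,dy\cdot\beta-2B$. For each $s$, the integral over $\{s\}\times\R^2$ of the energy density of $U_*+\mu\eta$ in the metric $g_*+\lambda k$ has mixed derivative
\begin{equation}\label{eq:flat-mixed}
 \partial_\lambda\partial_\mu\big|_{\lambda=\mu=0}
 =-\sum_{j,\alpha}\beta^j_\alpha\,\partial_\alpha\bigl(Z_j,\eta(s,\cdot)\bigr)_{L^2(\R^2)} .
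\end{equation}
In particular, $\partial_\lambda|_{\lambda=0}S_{g_*+\lambda k}(U_*)=\sum_j(\Div\beta^j)Z_j$ lies in the range of $\Pi_*$.
\end{lemma}

\begin{proof}
On the components $a_\alpha$, the operator $L_*$ is $\Delta_s+\Delta_y+f_1^2$. The operator $\Delta_y+f_1^2$ is injective with essential spectrum $[1,\infty)$, so it has a positive lower bound. On the other components, $L_*$ is the sum of $\Delta_s$ and the planar operator. This proves the commutation and \eqref{eq:flat-coercive} with the $L^2$ norm on the right. G{\aa}rding's inequality then gives the $H^1$ norm.

The $\lambda$-derivative of the density at a pair $U$ is
\[
 -\tfrac12\abs{\bu}^2\tr B
 +B^{\alpha\alpha'}\bigl(\ip{D_\alpha u}{D_{\alpha'}u}+\ip{\iota_\alpha F}{\iota_{\alpha'}F}\bigr)
 -\beta^j_\alpha\bigl(\ip{D_\alpha u}{D_ju}+\ip{\iota_\alpha F}{\iota_jF}\bigr).
\]
Take $U=U_*+\mu\eta$, differentiate at $\mu=0$, and integrate in $y$. The first term gives zero because the planar vortex is critical. The second is quadratic in $\mu$. The third gives
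\[
 -\beta^j_\alpha\int_{\R^2}\Bigl(\ip{\partial_\alpha w-\ii a_\alpha u_*}{D_ju_*}
 +(\partial_\alpha a_l-\partial_la_\alpha)F_{jl}\Bigr)dy .
\]
After an integration by parts, the terms containing $a_\alpha$ cancel by the field equation $\partial_lF_{jl}=\ip{D_ju_*}{\ii u_*}$. What remains is \eqref{eq:flat-mixed}. Integrating it over $s$ proves the last assertion.
\end{proof}

\section{The moving quadric}\label{sec:surface}

From now on $\Lambda$ is large, and all constants are independent of it. The symbol $O(\lambda)$ denotes a quantity bounded by a constant multiple of $\lambda$; for a smooth coefficient, the same bound is understood for each derivative. Put
\[
 \zeta=t+\ii\Lambda,\qquad P(z,t)=z\cdot z-\zeta,\qquad r=\abs z .
\]
Then $\Sigma=\{P=0\}$, and $r^2\ge\abs\zeta\ge\Lambda$ on $\Sigma$. The group $\SO(3)$ acts on $\Sigma$ through its action on $\C^3$. The word \emph{invariant} will always refer to this action.

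\subsection{The Jacobi Operator}

The normal bundle of $\Sigma$ has the invariant orthonormal frame
\[
 n_1=\frac{(2\bar z,-1)}{(4r^2+1)^{1/2}},\qquad n_2=\frac{(\ii\bar z,0)}r .
\]
We identify the normal field $W_1n_1+W_2n_2$ with the function $W=W_1+\ii W_2$. The normal connection is then $\nabla W=dW+\ii\omega W$ for a real one-form $\omega$. Let $\II$ be the second fundamental form, $H$ its trace, and $\II^W=\ip\II W$. We write
\[
 \bj W=(r^{-1}W,\nabla W).
\]
Consider the quadratic forms
\[
 \cJ(W)=\int_\Sigma\bigl(\abs{\nabla W}^2-\abs{\II^W}^2\bigr),
 \qquad
 \cD(W)=\int_\Sigma r^{-2}\abs{d(rW)}^2 .
\]
Their operators are denoted by $J$ and $J_0$. Thus $J_0W=\Delta W-r\Delta(r^{-1})W$.

Away from a set of measure zero, the slice $\Sigma_t$ is parametrized by
\[
 z=\sqrt\zeta\,(\cosh\tau\,e_1+\ii\sinh\tau\,e_2),
 \qquad \tau>0,\quad (e_1,e_2,e_3)\in\SO(3).
\]
Define left-invariant forms by $de_1=\sigma_3e_2-\sigma_2e_3$ and $de_2=-\sigma_3e_1+\sigma_1e_3$. The dual vector fields $K_1,K_2,K_3$ satisfy $[K_1,K_2]=K_3$. On the slice,
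\begin{equation}\label{eq:dz}
 dz=\sqrt\zeta\,\bigl[(\sinh\tau\,e_1+\ii\cosh\tau\,e_2)(d\tau-\ii\sigma_3)
 -(\cosh\tau\,\sigma_2-\ii\sinh\tau\,\sigma_1)e_3\bigr].
\end{equation}
Hence $r^2=\abs\zeta\cosh2\tau$, and the metric of $\Sigma_t$ is
\begin{equation}\label{eq:slice-metric}
 \abs\zeta\bigl[\cosh2\tau\,(d\tau^2+\sigma_3^2)+\cosh^2\tau\,\sigma_2^2+\sinh^2\tau\,\sigma_1^2\bigr].
\end{equation}
Put $\Omega=r^{-2}\tanh2\tau\,K_3$. This vector field is tangent to the orbits of $\SO(3)$.

\begin{lemma}\label{lem:geometry}
There is $\kappa\in(0,1/10)$ such that $(s,y)\mapsto s+y_1n_1+y_2n_2$ embeds the set $\{s\in\Sigma,\ \abs y<4\kappa r(s)\}$. On $\Sigma$,
\begin{equation}\label{eq:geometry}
 \abs{\nabla^k\II}+\abs{\nabla^k\omega}\le C_kr^{-1-k},\qquad
 \abs{\nabla^kH}\le C_kr^{-3-k},
\end{equation}
and
\begin{equation}\label{eq:JJ0}
 JW=J_0W-2\ii\,\partial_\Omega W+O(r^{-2})\,\bj W .
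\end{equation}
\end{lemma}

\begin{proof}
Fix $(z_0,t_0)\in\Sigma$, put $r_0=\abs{z_0}$, and write $(z,t)=(r_0z',t_0+r_0t')$. The equation of $\Sigma$ becomes
\[
 z'\cdot z'=r_0^{-2}\zeta(t_0)+r_0^{-1}t',\qquad \abs{r_0^{-2}\zeta(t_0)}\le1 .
\]
Consider the region $1/2\le\abs{z'}\le2$, $\abs{t'}\le1$. There, in every $C^k$ norm, the rescaled submanifold and its normal frame are within $O(r_0^{-1})$ of the rescaled cylinder $\Sigma_{t_0}\times\R$ with its frame $(\bar z/r,\ii\bar z/r)$. In this region the cylinders lie in a compact family of smooth submanifolds. This proves the first assertion and the bounds on $\II$ and $\omega$.

Since $P$ is harmonic on $\R^7$ and vanishes on $\Sigma$,
\[
 dP(H)=\sum_j\nabla^2P(n_j,n_j)=-\frac{2\bar\zeta}{r^2(4r^2+1)} .
\]
As $dP(n_1)=(4r^2+1)^{1/2}$ and $dP(n_2)=2\ii r$, the bounds on $H$ follow.

Both $J$ and $J_0$ have principal part $\Delta$. By the same comparison, \eqref{eq:JJ0} follows once we show that $J=J_0-2\ii\partial_\Omega$ on the slice $\Sigma_t\subset\C^3$. There \eqref{eq:dz} gives
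\[
 \omega=-r^{-2}\operatorname{Im}(\bar z\cdot dz)=\tanh2\tau\,\sigma_3 .
\]
Thus $\omega^\sharp=\Omega$, $\delta\omega=0$ and $\abs\omega^2=r^{-2}\tanh^22\tau$. Differentiating $z\cdot v=0$ gives $\II(v,v')=-(v\cdot v')\bar z/r^2$. In the unitary tangent frame determined by \eqref{eq:dz}, the bilinear form $v\cdot v'$ is diagonal, with entries of modulus $\sech2\tau$ and $1$. Therefore
\[
 \abs{\II^W}^2=2r^{-2}(1+\sech^22\tau)\abs W^2 .
\]
Finally, $\Delta r^2=-8$ and $\abs{dr}=\tanh2\tau$, so $r\Delta(r^{-1})=r^{-2}(4-3\tanh^22\tau)$. Combining these formulas,
\[
 J=\Delta-2\ii\partial_\Omega+r^{-2}(3\tanh^22\tau-4)=J_0-2\ii\partial_\Omega .\qedhere
\]
\end{proof}

\subsection{Hardy's Inequality And Strict Stability}

Put $\rho=\abs\zeta^{1/2}\sinh\tau$, so that $r^2=\abs\zeta+2\rho^2$. An invariant function on $\Sigma$ is a function of $(\rho,t)$. We regard it as an axially symmetric function of $q=(p,t)\in\R^2\times\R$, with $\abs p=\rho$. If $s\in\Sigma$ corresponds to $q$, then
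\begin{equation}\label{eq:q}
 \rho\le r,\qquad \abs q\le2r^2,\qquad \abs q\le\abs s,\qquad r\le\abs s .
\end{equation}

The gradient of $t$ on $\Sigma$ is $(2\bar z,4r^2)/(4r^2+1)$. Hence
\begin{equation}\label{eq:coarea}
 dV_\Sigma=(1+O(r^{-2}))\,dV_{\Sigma_t}\,dt,\qquad
 \ip{d\rho}{dt}=-\frac{2t\rho}{\abs\zeta(4r^2+1)}=O(r^{-1}).
\end{equation}
By \eqref{eq:slice-metric}, $r^{-2}dV_{\Sigma_t}=\rho\,d\rho\,d\sigma$, where $d\sigma$ is Haar measure. The restriction of $d\rho$ to a slice has squared length $\cosh^2\tau/\cosh2\tau\in[1/2,1]$. So, on invariant functions, $r^{-2}dV_\Sigma$ is comparable to Lebesgue measure on $\R^3$, and for invariant $W$,
\begin{equation}\label{eq:R3}
 \cD(W)=\int_{\R^3}\ip{\mathbf a\nabla\varphi}{\nabla\varphi}\,dq,\qquad \varphi=rW .
\end{equation}
Here $\mathbf a$ is a real, symmetric, axially symmetric, measurable matrix with $C^{-1}\le\mathbf a\le C$.

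\begin{lemma}\label{lem:hardy}
For $0<\vartheta\le1$ and every compactly supported $W\in H^1$,
\[
 \int_\Sigma\bigl(r^{-\vartheta}\abs{\bj W}^2+\abs s^{-2}\abs W^2\bigr)\le C_\vartheta\,\cD(W).
\]
\end{lemma}

\begin{proof}
With $\varphi=rW$ we have $\abs{\bj W}^2\le C(r^{-2}\abs{d\varphi}^2+r^{-4}\abs\varphi^2)$. Split $\varphi$ into its average over $\SO(3)$ and the remainder. Neither part has a larger value of $\cD$. Since $\abs{K_j}\le r$, the Poincar\'e inequality on $\SO(3)$ bounds $\int r^{-4}\abs\varphi^2$ by $C\cD$ for the remainder.

For the average we use \eqref{eq:R3}. By \eqref{eq:q}, $r^{-2-\vartheta}\le Cm$, where $m=\rho^{\vartheta-2}\abs q^{-\vartheta}$, and $\abs s^{-2}\le\abs q^{-2}$. The vector field $Y=m\,(p,0)$ satisfies
\[
 \Div Y\ge\vartheta m-\vartheta\abs q^{-2},\qquad \abs Y^2\le m .
\]
Multiplying by $\abs\varphi^2$ and integrating gives
\[
 \int_{\R^3}m\abs\varphi^2\le C_\vartheta\int_{\R^3}\bigl(\abs{\nabla\varphi}^2+\abs q^{-2}\abs\varphi^2\bigr).
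\]
The classical inequality $\int\abs q^{-2}\abs\varphi^2\le4\int\abs{\nabla\varphi}^2$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:jacobi}
Every compactly supported $W\in H^1$ satisfies
\[
 \cJ(W)\ge\frac13\cD(W)-C\int_\Sigma r^{-1}\abs{\bj W}^2 .
\]
\end{proposition}

\begin{proof}
We may assume that $W$ is smooth. Put $\varphi=rW$. By \eqref{eq:JJ0} and \eqref{eq:coarea}, it suffices to prove, on each slice,
\begin{equation}\label{eq:slice}
 2\left|\int_{\Sigma_t}r^{-2}\ip{\ii\partial_\Omega\varphi}\varphi\right|
 \le\frac23\int_{\Sigma_t}r^{-2}\abs{d\varphi}^2 .
\end{equation}
In the rest of this proof, norms and products are those of $L^2(\SO(3))$. Set
\[
 m(\tau)=(\ii K_3\varphi,\varphi),\qquad
 N(\tau)=\tanh\tau\,\norm{K_2\varphi}^2+\coth\tau\,\norm{K_1\varphi}^2 .
\]
By \eqref{eq:slice-metric}, the left-hand side of \eqref{eq:slice} is $\abs{\int\tanh^22\tau\;m\,d\tau}$. The integral on the right is
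\[
 \int_0^\infty\Bigl[\tfrac12\tanh2\tau\,\bigl(\norm{\partial_\tau\varphi}^2+\norm{K_3\varphi}^2\bigr)+N\Bigr]d\tau .
\]
The operator $\ii K_3$ has integer spectrum, so $\abs m\le\norm{K_3\varphi}^2$. Since $K_3=[K_1,K_2]$, we also have $\abs m\le2\norm{K_1\varphi}\norm{K_2\varphi}\le N$. Therefore
\[
 \tanh^22\tau\,\abs m\le\tfrac13\tanh2\tau\,\norm{K_3\varphi}^2+\tfrac23N,
\]
which proves \eqref{eq:slice}.
\end{proof}

We will also have to solve $J_0V=f$ when $f$ decays too slowly for $\cD(V)$ to be finite. Let $\abs{\,\cdot\,}_k(s)$ denote the $C^{k,1/2}$ norm on the unit ball of $\Sigma$ centered at $s$. The following result is proved in Appendix~\ref{app:linear}.

\begin{proposition}\label{prop:solve}
Let $\bE$ and $\bF$ be invariant fields on $\Sigma$ with $r^2\abs\bE_1+r^3\abs\bF_0\le M$. There is an invariant normal field $V$, depending linearly on $(\bE,\bF)$, such that $\abs{\bj V}_1\le CMr^{-11/8}$ and
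\begin{equation}\label{eq:solve}
 \cD(V,W)=\int_\Sigma\bigl(\ip\bE{\bj W}+\ip\bF W\bigr)
\end{equation}
for all smooth compactly supported $W$.
\end{proposition}

\section{The approximate solution}\label{sec:approx}

\subsection{Definition And Comparison With The Flat Sheet}

In the coordinates $(s,y)$ of Lemma~\ref{lem:geometry},
\[
 g_0=\abs\Theta^2+\abs{(I-\II^y)\,ds}^2,\qquad \Theta=dy+\ii\omega y .
\]
We call a form \emph{vertical} if it is built from the components of $\Theta$. Fix a smooth cutoff $\chi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi=\chi_0(\abs y/\kappa r(s))$. In the tube define $U_0=(A_0,u_0)$ by
\[
 u_0=\bigl(1-\chi(1-f_1)\bigr)e^{\ii\theta},\qquad
 A_0=d\theta-\chi(1-f_2)(d\theta+\omega).
\]
Where $\chi=0$ this is a pure gauge. We extend it by the vacuum $(0,1)$, using the transition function $e^{\ii\theta}$. The resulting line bundle over $\R^7$ is trivial. The action of $\SO(3)$ lifts to it and preserves $U_0$.

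We write $O_e(\lambda)$ for a term of size $O\bigl(\lambda(1+\abs y)^Ce^{-\abs y/2}\bigr)$. Where $\chi\ne1$ we have $\abs y\ge\kappa r$, so any $O_e(1)$ term there is also $O_e(r^{-2})$. For this reason the cutoff contributes only to the error terms below.

For a normal field $W$, let $X_W=\chi\,W(s)$, regarded as a vector field on $\R^7$, and abbreviate $g_W=g_{X_W}$. Then $\nabla X_W=O(1)\,\bj W(s)$. Where $\chi=1$,
\begin{equation}\label{eq:gW}
 g_W=\abs{\Theta+\nabla W}^2+\abs{(I-\II^{y+W})\,ds}^2 .
\end{equation}
Put $Z_W=\cL_{X_W}U_0$, and let $\Pi$ be the orthogonal projection of $L^2(\R^7)$ onto the pairs $Z_W$. It acts separately on each normal disc, with a kernel that is $O_e(1)$ in both variables.

Fix $s_0\in\Sigma$, put $r=r(s_0)$, and use geodesic normal coordinates $s\in\R^5$ at $s_0$. For bounded $\abs s$ and $\abs y<3\kappa r$, the definitions and \eqref{eq:geometry} give
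\begin{equation}\label{eq:freeze}
\begin{gathered}
 g_0=g_*+O\Bigl(\frac{1+\abs y}r\Bigr),\qquad U_0=U_*+O_e(r^{-1}),\\
 \frac d{d\lambda}\Big|_{\lambda=0}g_{\lambda W}
 =2\,dy\cdot\nabla W-2\,\II^W+O\Bigl(\frac{1+\abs y}r\Bigr)\bj W .
\end{gathered}
\end{equation}
Likewise, the kernel of $\Pi-\Pi_*$ is $O_e(r^{-1})$ in both variables. The leading term in the last line of \eqref{eq:freeze} has the form considered in Lemma~\ref{lem:flat}.

\subsection{The Energy Of A Normal Disc}

For a pair $U$, define
\[
 I_U(\bj W)=\int_{\abs y<3\kappa r}\mathfrak e(\nabla X_W,\bu)\det(I-\II^y)\,dy .
\]
At each $s\in\Sigma$ this is a smooth function of the value $\bj W(s)$ in a fixed neighborhood of zero. Primes will denote derivatives with respect to this value. For small compactly supported $W$,
\begin{equation}\label{eq:EI}
 E_{g_W}(U)-E(U)=\int_\Sigma\bigl(I_U(\bj W)-I_U(0)\bigr).
\end{equation}

\begin{lemma}\label{lem:expansion}
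We have $S(U_0)=O_e(r^{-2})$. All derivatives of $I_{U_0}$ are $O(1)$, and
\[
 I_{U_0}'(0)=O(r^{-2}),\qquad
 I_{U_0}''(0)[\bj W,\bj W]=\pi\bigl(\abs{\nabla W}^2-\abs{\II^W}^2\bigr)+O(r^{-1})[\bj W,\bj W].
\]
\end{lemma}

\begin{proof}
Where $\chi=1$,
\[
 D u_0=\bigl(df_1+\ii f_1(1-f_2)(d\theta+\omega)\bigr)e^{\ii\theta},\qquad
 F_0=df_2\wedge(d\theta+\omega)-(1-f_2)\,d\omega .
\]
The term containing $d\omega$ is $O_e(r^{-2})$. The other terms are the vertical forms obtained from $Du_*$ and $F_*$ by replacing $dy$ with $\Theta$. Thus, up to $O_e(r^{-2})$, the first variation at $U_0$ is the planar first variation on each disc, taken with the measure $\det(I-\II^y)\,dy$. Since $U_*$ is a solution, $S(U_0)$ is bounded by $O_e(1)$ times
\[
 \nabla_y\log\det(I-\II^y)=-H+O(\abs yr^{-2}),
\]
plus $O_e(r^{-2})$. This proves the first assertion.

The bound on all derivatives of $I_{U_0}$ follows from \eqref{eq:density}. Discarding the term containing $d\omega$ and the region $\chi\ne1$ changes these derivatives by $O(r^{-2})$. By \eqref{eq:gW}, the forms $\Theta+\nabla W$ and $(I-\II^{y+W})\,ds$ give an orthonormal coframe for $g_W$. Put $\mathsf C=\nabla W\circ(I-\II^{y+W})^{-1}$. The vortex equations give $\ip{D_ju_*}{D_ku_*}=\frac12\abs{Du_*}^2\delta_{jk}$ and $\frac12\abs{Du_*}^2+\abs{F_*}^2=\frac12e_*$. Hence the integrand of $I_{U_0}$ becomes
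\[
 \frac{e_*}2\Bigl(1+\frac12\abs{\mathsf C}^2+O(\abs{\mathsf C}^4)\Bigr)\det(I-\II^{y+W}).
\]
Now expand
\[
 \det(I-\II^{y+W})=1-\ip H{y+W}+\tfrac12\ip H{y+W}^2-\tfrac12\abs{\II^{y+W}}^2+\cdots,
\]
where the omitted terms of degree $k\ge3$ in $y+W$ have coefficients $O(r^{-k})$. The term $\ip{\II^y}{\II^W}$ integrates to zero against the radial function $e_*$. Since $H=O(r^{-3})$, all other terms linear in $W$ integrate to $O(r^{-3})W=O(r^{-2})\,\bj W$. The quadratic terms integrate to $\frac\pi2(\abs{\nabla W}^2-\abs{\II^W}^2)$, with an error $O(r^{-1})[\bj W,\bj W]$.
\end{proof}

\subsection{The Linearized Operator}

Write $L_0=L_{U_0}$ and $G_0=G_{U_0}$.

\begin{lemma}\label{lem:coercive}
For every $\xi\in H^1(\R^7)$,
\[
 (L_0\xi,\xi)+2\norm{\Pi\xi}_2^2\ge c\norm\xi_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
Fix a large $\ell$. Choose a partition $\psi_\infty^2+\sum_k\psi_k^2=1$, with $\psi_k=\phi_k(s)\phi(y)$ and with the squared gradients summing to at most $C\ell^{-2}$. Here $\phi=1$ for $\abs y\le\ell$ and $\phi=0$ for $\abs y\ge2\ell$. The functions $\phi_k$ are supported in balls of radius $\ell$ in $\Sigma$, and $\sum\phi_k^2=1$. Since $L_0$ is $\nabla^*\nabla$ plus a term of order zero,
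\[
 (L_0\xi,\xi)\ge\sum_{k\le\infty}(L_0\psi_k\xi,\psi_k\xi)-C\ell^{-2}\norm\xi_2^2 .
\]
On the support of $\psi_\infty$, \eqref{eq:L} gives $L_0\ge\nabla^*\nabla+\frac12$. For finite $k$, \eqref{eq:freeze} and \eqref{eq:flat-coercive} give, once $\Lambda$ is large depending on $\ell$,
\[
 (L_0\psi_k\xi,\psi_k\xi)+\norm{\Pi\psi_k\xi}_2^2\ge c\norm{\psi_k\xi}_{H^1}^2 ,
\]
with $c$ independent of $\ell$. Finally,
\[
 \sum_{k<\infty}\norm{\Pi\psi_k\xi}_2^2=\norm{\Pi\phi\xi}_2^2
 \le2\norm{\Pi\xi}_2^2+Ce^{-\ell/4}\norm\xi_2^2 .
\]
Sum these estimates and take $\ell$ large.
\end{proof}

On $\R^7$ put $\sd=\operatorname{dist}(\cdot,\Sigma)$ and $\varrho=(\abs z^2+\abs\zeta)^{1/2}$. Then $\varrho\ge\Lambda^{1/2}$, $\abs{d\varrho}\le2$, and $\varrho$ is comparable to $r(s)$ in the tube. For a variation $\xi$, let $\abs\xi_k(x)$ be its $C^{k,1/2}$ norm on $B_1(x)$, computed with the connection $A_0$. For a constant $b>0$, set
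\[
 \norm\xi_{(k)}=\sup_{\R^7}\varrho^2e^{b\sd}\abs\xi_k .
\]
The next result is also proved in Appendix~\ref{app:linear}.

\begin{proposition}\label{prop:inverse}
Fix $b>0$ small, and then take $\Lambda$ large. If $\norm f_{(0)}<\infty$ and $\Pi f=0$, there is a unique $\xi$ with $\norm\xi_{(2)}<\infty$, $\Pi\xi=0$ and $(1-\Pi)L_0\xi=f$. It satisfies $\norm\xi_{(2)}\le C\norm f_{(0)}$.
\end{proposition}

The projection $\Pi$ is bounded in each of these norms. By uniqueness, $\xi$ is invariant whenever $f$ is.

\section{The exact solution}\label{sec:exact}

\begin{proposition}\label{prop:existence}
For large $\Lambda$ there is a solution $U_0+\widetilde\xi$ on $\R^7$, gauge equivalent to a smooth one, such that
\begin{equation}\label{eq:close}
 \abs{\widetilde\xi}+\abs{\nabla\widetilde\xi}\le C\varrho^{-1/4}e^{-b\sd}.
\end{equation}
\end{proposition}

\begin{proof}
Instead of displacing the vortex sheet, we keep it fixed and change the metric by a diffeomorphism. For a normal field $V$ put
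\[
 \norm V_*=\sup_\Sigma r^{5/4}\abs{\bj V}_1 .
\]
Let $\mathcal B$ be the set of invariant pairs $(V,\xi)$ with
\[
 \norm V_*\le1,\qquad \norm\xi_{(2)}\le M,\qquad \Pi\xi=0,
\]
where $M$ will be fixed below. We give $\mathcal B$ the complete metric induced by $\norm V_*+\norm\xi_{(2)}$. Constants written $C_M$ may depend on $M$. For $(V,\xi)\in\mathcal B$, the map $\Phi=\mathrm{id}+X_V$ is a $C^{2,1/2}$ diffeomorphism of $\R^7$. Put
\[
 g=g_V=\Phi^*g_0,\qquad U=U_0+\xi,\qquad \cR=S_g(U)+T_UG_0\xi .
\]
We will solve the system
\begin{align}
 (1-\Pi)\cR&=0,\label{eq:A}\\
 (\cR,\cL_YU)_g&=0\quad\text{for }Y=(d\Phi)^{-1}X_W,\label{eq:B}
\end{align}
where $W$ runs over all smooth compactly supported normal fields.

\smallskip
\noindent\emph{The first equation.}
The expression $\cR$ is a smooth function of $\nabla X_V$, $\nabla^2X_V$ and the derivatives of $\xi$ of order at most two. At $\xi=0$, each term that depends on $V$ contains a factor $Du_0$ or $F_0$, or a derivative of one of them. Hence
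\[
 \cR=S(U_0)+L_0\xi+\cM V+\cN(V,\xi),\qquad
 \cM V=\frac d{d\lambda}\Big|_{\lambda=0}S_{g_{\lambda V}}(U_0),
\]
where
\[
 \abs{\cM V}_0\le C\abs{\bj V}_1e^{-\sd/4},\qquad
 \abs\cN_0\le C\Bigl(\abs{\bj V}_1^2e^{-\sd/4}+\bigl(\abs{\bj V}_1+\abs\xi_2\bigr)\abs\xi_2\Bigr).
\]
The terms containing $V$ are evaluated at the nearest point of $\Sigma$, and are absent outside the tube. The corresponding quadratic estimate holds for differences of $\cN$.

By Lemma~\ref{lem:flat} and \eqref{eq:freeze}, the leading part of $\cM V$ lies in the range of $\Pi$. More precisely,
\[
 \abs{(1-\Pi)\cM V}_0\le Cr^{-1}\abs{\bj V}_1e^{-\sd/4}\le Cr^{-9/4}e^{-\sd/4}\norm V_* .
\]
Since $r\ge\Lambda^{1/2}$, equation \eqref{eq:A} takes the form
\begin{equation}\label{eq:A2}
 (1-\Pi)L_0\xi=-(1-\Pi)S(U_0)+f(V,\xi).
\end{equation}
Here $\Pi f=0$. In the norm $\norm\cdot_{(0)}$, both $f$ and its Lipschitz constant on $\mathcal B$ are at most $C_M\Lambda^{-1/8}$. By Lemma~\ref{lem:expansion}, $\norm{S(U_0)}_{(0)}\le C$. The same bounds show that
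\begin{equation}\label{eq:Ssize}
 \abs{S_g(U)}_0\le C_M\varrho^{-5/4}e^{-b\sd}.
\end{equation}

\smallskip
\noindent\emph{The second equation.}
The diffeomorphisms $\Phi^{-1}\circ(\mathrm{id}+X_{V+\lambda W})$ have initial velocity $Y$ and pull $g$ back to $g_{V+\lambda W}$. By \eqref{eq:inner1} and \eqref{eq:GL}, equation \eqref{eq:B} is therefore
\begin{equation}\label{eq:B2}
 \int_\Sigma I_U'(\bj V)[\bj W]
 =\int_{\R^7}G_0\xi\,\Bigl(\ip F{dY^\flat}_g-\ip{S^A}{Y^\flat}_g\Bigr)dV_g ,
\end{equation}
where $S^A$ is the first component of $S_g(U)$. We examine each term.

The fields $\bu$ of $U$ and of $U_0$ differ by at most $C_M\varrho^{-2}e^{-b\sd}$ in the norm $\abs{\,\cdot\,}_1$. So $I'_U-I'_{U_0}$ has size $C_Mr^{-2}$. Lemma~\ref{lem:expansion} and Taylor's formula show that the left-hand side of \eqref{eq:B2} equals $\pi\cJ(V,W)+\int\ip{\bE_1}{\bj W}$, with
\[
 \abs{\bE_1}_1\le C\bigl(r^{-2}+r^{-1}\abs{\bj V}_1+\abs{\bj V}_1^2\bigr)+C_Mr^{-2}\le C_Mr^{-2}.
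\]
As $V$ is invariant, $\partial_\Omega V=0$. Hence \eqref{eq:JJ0} gives
\[
 \cJ(V,W)=\cD(V,W)+\int_\Sigma\ip{\bF_1}W,\qquad \abs{\bF_1}_0\le Cr^{-13/4}.
\]

On the right of \eqref{eq:B2}, we have $Y^\flat=\sum_aX_W^a\,d\Phi^a$ and $dY^\flat=\sum_adX_W^a\wedge d\Phi^a$. Integrate over the normal discs. The first term becomes $\int\ip{\bE_2}{\bj W}$ with $\abs{\bE_2}_1\le C_Mr^{-2}$. By \eqref{eq:Ssize}, the second becomes $\int\ip{\bF_2}W$ with $\abs{\bF_2}_0\le C_Mr^{-13/4}$.

Thus \eqref{eq:B} is equation \eqref{eq:solve}, with invariant data $\bE(V,\xi)$ and $\bF(V,\xi)$. In the norm $\sup(r^2\abs\bE_1+r^3\abs\bF_0)$ these data are bounded by $C_M$. They are fiber integrals of smooth functions of $V$, $\xi$ and their derivatives. The same estimates, applied to differences, bound their Lipschitz constant on $\mathcal B$ by $C_M$.

\smallskip
\noindent\emph{The fixed point.}
Given $(V,\xi)\in\mathcal B$, apply Proposition~\ref{prop:inverse} to the right-hand side of \eqref{eq:A2} to obtain $\xi'$. Apply Proposition~\ref{prop:solve} to $(\bE,\bF)$ to obtain $V'$. Since $r^{-11/8}\le\Lambda^{-1/16}r^{-5/4}$,
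\[
 \norm{\xi'}_{(2)}\le C+C_M\Lambda^{-1/8},\qquad \norm{V'}_*\le C_M\Lambda^{-1/16}.
\]
The map $(V,\xi)\mapsto(V',\xi')$ has Lipschitz constant at most $C_M\Lambda^{-1/16}$. Choose $M=2C$ and then $\Lambda$ large. The map is then a contraction of $\mathcal B$, and its fixed point solves \eqref{eq:A} and \eqref{eq:B}.

\smallskip
\noindent\emph{Recovering the field equations.}
By \eqref{eq:A}, $\cR=Z_m$ for a continuous normal field $m$. On each disc, the pairing of $Z_m$ with $\cL_YU$ is a bilinear form in $(m(s),W(s))$. It tends to $\pi\ip mW$, uniformly in $s$, as $\Lambda\to\infty$. So \eqref{eq:B} forces $m=0$, that is, $\cR=0$.

Apply $G_U$, taken in the metric $g$. By \eqref{eq:gauge},
\[
 (\Delta_g+\abs u^2)\,G_0\xi=0
\]
weakly. Since $G_0\xi\to0$ at infinity, the maximum principle gives $G_0\xi=0$. Hence $S_g(U)=0$, and $\Phi_*U$ is a solution for the Euclidean metric.

Identify the fibers over $x$ and $\Phi(x)$ by parallel transport for $A_0$ along the segment joining them. Integrating $\cL_{X_V}U_0$ along these segments shows that $\Phi^*U_0-U_0$ has local $C^1$ norm at most $C(\abs V+\abs{\bj V}_1)e^{-\sd/4}$. As $\abs V\le r^{-1/4}$, the pair $\Phi_*U=U_0+\widetilde\xi$ satisfies \eqref{eq:close}. It is of class $C^{1,1/2}$. Solving one Poisson equation gives a $C^{2,1/2}$ transformation to Coulomb gauge. In that gauge the field equations are a semilinear elliptic system, so the solution is smooth.
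\end{proof}

\section{Stable Yang--Mills--Higgs fields on $\R^n$}\label{sec:stability}

\subsection{The Second Variation}

In this subsection $U=U_0+\widetilde\xi$ is the solution of Proposition~\ref{prop:existence}. The test variations are not assumed to be invariant.

\begin{proposition}\label{prop:stable}
For large $\Lambda$ and every $\eta\in H^1$,
\[
 \widehat Q_U(\eta)\ge c\int_{\R^7}\frac{\abs\eta^2}{1+\abs x^2}.
\]
\end{proposition}

\begin{proof}
We may assume that $\eta$ has compact support. By \eqref{eq:close}, the linear map $W(s)\mapsto\Pi\cL_{X_W}U$ on each disc is close to $W(s)\mapsto Z_W$. It is therefore an isomorphism onto the range of $\Pi$, and we can write
\[
 \eta=\Xi+\eta',\qquad \Xi=\cL_{X_W}U,\qquad \Pi\eta'=0 ,
\]
with $W$ and $\eta'$ compactly supported and in $H^1$. Then
\begin{equation}\label{eq:split}
 \widehat Q_U(\eta)\ge Q_U(\Xi)+2Q_U(\Xi,\eta')+2(G_U\Xi,G_U\eta')+\widehat Q_U(\eta').
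\end{equation}
By \eqref{eq:inner2} and \eqref{eq:EI},
\begin{equation}\label{eq:QI}
 Q_U(\Xi)=\int_\Sigma I''_U(0)[\bj W,\bj W],\qquad
 Q_U(\Xi,\eta')=-\frac d{d\mu}\Big|_{\mu=0}\int_\Sigma I'_{U+\mu\eta'}(0)[\bj W].
\end{equation}
These identities are gauge invariant, and they extend from smooth fields to $H^1$ by density. Put
\[
 \mathcal A=\int_\Sigma r^{-1/4}\abs{\bj W}^2 .
\]

\smallskip
\noindent\emph{The displacement term.}
By \eqref{eq:density} and \eqref{eq:close}, $\abs{I_U''(0)-I_{U_0}''(0)}\le Cr^{-1/4}$. Lemma~\ref{lem:expansion} and Proposition~\ref{prop:jacobi} give
\[
 Q_U(\Xi)\ge\pi\cJ(W)-C\mathcal A\ge\frac\pi3\cD(W)-C\mathcal A .
\]

\smallskip
\noindent\emph{The mixed terms.}
Let $\nu(s)$ be the $L^2$ norm of $(\eta',\nabla\eta')$ on the normal disc at $s$. The second integrand in \eqref{eq:QI} is the integral over this disc of an expression that is linear in each of $\nabla X_W$, $\bu$ and $(\eta',\nabla\eta')$.

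By \eqref{eq:close}, replacing $U$ with $U_0$ changes it by at most $Cr^{-1/4}\abs{\bj W}\nu$. By \eqref{eq:freeze}, passing next to the flat sheet, with $\chi\eta'$ in place of $\eta'$, changes it by at most $Cr^{-1}\abs{\bj W}\nu$. The resulting expression is \eqref{eq:flat-mixed} with $\beta=\nabla W$. We have $\Pi\eta'=0$ on every disc, and the kernels of $\Pi$ and $\Pi_*$ differ by $O_e(r^{-1})$. Hence the $s$-derivatives of $(Z_j,\chi\eta')_{L^2(\R^2)}$ are bounded by $Cr^{-1}\nu$. Altogether,
\[
 \abs{Q_U(\Xi,\eta')}\le C\int_\Sigma r^{-1/4}\abs{\bj W}\nu\le C\mathcal A^{1/2}\norm{\eta'}_{H^1}.
\]

Since $U$ is a solution, \eqref{eq:GL} gives $G_U\Xi=\ip F{dX_W^\flat}$. Where $\chi=1$, the field $X_W$ is constant on each disc, so $dX_W^\flat$ vanishes on the disc. On the other hand, $F$ is vertical up to an error $Cr^{-1/4}e^{-b\abs y}$. Thus $\abs{G_U\Xi}\le Cr^{-1/4}e^{-b\abs y}\abs{\bj W}$, and
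\[
 \abs{(G_U\Xi,G_U\eta')}\le C\mathcal A^{1/2}\norm{\eta'}_{H^1}.
\]

\smallskip
\noindent\emph{The orthogonal term.}
By \eqref{eq:L} and \eqref{eq:close}, the forms of $L_U$ and $L_0$ differ by at most $C\Lambda^{-1/8}\norm\cdot_{H^1}^2$. Since $\Pi\eta'=0$, Lemma~\ref{lem:coercive} gives $\widehat Q_U(\eta')\ge c\norm{\eta'}_{H^1}^2$.

\smallskip
\noindent\emph{Conclusion.}
Insert these estimates in \eqref{eq:split} and use Young's inequality:
\[
 \widehat Q_U(\eta)\ge\frac\pi3\cD(W)-C\mathcal A+c\norm{\eta'}_{H^1}^2 .
\]
Lemma~\ref{lem:hardy} with $\vartheta=1/8$ gives $\mathcal A\le C\Lambda^{-1/16}\cD(W)$. For large $\Lambda$, therefore,
\[
 \widehat Q_U(\eta)\ge\tfrac12\cD(W)+c\norm{\eta'}_{H^1}^2 .
\]
Finally, $\abs\Xi\le C\abs We^{-b\abs y}$, and $\abs x\ge\abs s/2$ in the tube. Lemma~\ref{lem:hardy} then bounds $\int(1+\abs x^2)^{-1}\abs\Xi^2$ by $C\cD(W)$.
\end{proof}

\subsection{Proofs Of The Main Theorems}

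\begin{proof}[Proof of Theorem~\ref{thm:seven}]
Take the solution of Proposition~\ref{prop:existence}. The third assertion follows from Proposition~\ref{prop:stable} and Lemma~\ref{lem:gauge}.

The bound on the energy density follows from \eqref{eq:close}. Outside the tube, $\sd\ge c\varrho$, so the energy there is finite. Inside the tube, each normal disc carries bounded energy. Since $r^{-2}dV_\Sigma$ is comparable to Lebesgue measure on $\R^3$, the bounds \eqref{eq:q} show that $\Sigma\cap B_R$ has volume at most $CR^5$. This proves the second assertion.

We have $\abs{u_0}\ge c\min\{\sd,1\}$, and $u_*$ has a single nondegenerate zero. By \eqref{eq:close} and the inverse function theorem, $u$ has exactly one zero on each normal disc. This zero is nondegenerate and satisfies $\abs y\le Cr^{-1/4}$, and there are no other zeros. So the zero set $\Gamma$ is a smooth normal graph as claimed.

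Suppose that $\Gamma$ is invariant under translation along $\R v$, with $v=(v',v_0)\in\C^3\times\R$. For each $(z,t)\in\Sigma$, the line through $(z,t)$ with direction $v$ then stays within distance $2$ of $\Sigma$. Since $\abs{dP}\le2\abs z+1$, the polynomial
\[
 P\bigl((z,t)+\lambda v\bigr)=\lambda(2z\cdot v'-v_0)+\lambda^2\,v'\cdot v'
\]
is bounded by $C(1+\abs{z+\lambda v'})$. Letting $\lambda\to\infty$ gives $v'\cdot v'=0$ and
\[
 \abs{2z\cdot v'-v_0}\le C\abs{v'}\qquad\text{for all }(z,t)\in\Sigma .
\]
The asymptotic directions of $\Sigma_0$ fill the cone $z\cdot z=0$, which spans $\C^3$. Hence $v'=0$, and then $v_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pull the solution of Theorem~\ref{thm:seven} back to $\R^n=\R^7\times\R^{n-7}$. It remains a solution with Euclidean energy growth. By \eqref{eq:L}, its operator $L_U$ acts as $\Delta+\abs u^2$ on the new components of $a$. On the other components it is the sum of the seven-dimensional operator and the Laplacian of $\R^{n-7}$. Thus $\widehat Q_U\ge0$, and the solution is stable by Lemma~\ref{lem:gauge}.

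For a subset of $\R^n$, the directions of the lines along which it is translation invariant form a linear subspace. For the zero set $\Gamma\times\R^{n-7}$ of our solution, this subspace has codimension $7$.

The zero set of a vortex is $\Gamma'\times\R^{n-2m}$, where $\Gamma'\subset\C^m$ is complex analytic. If $\Gamma'$ contains a real line, it contains the complex line spanned by it, by the identity theorem. The invariance subspace of $\Gamma'$ is therefore complex. So for a vortex the codimension is even, and our solution is not a vortex.
\end{proof}

\appendix
\section{Two linear estimates}\label{app:linear}

\begin{proof}[Proof of Proposition~\ref{prop:solve}]
We may assume $M=1$. With $\varphi=rV$ and $\psi=rW$, equation \eqref{eq:solve} becomes
\begin{equation}\label{eq:phi}
 \int_\Sigma r^{-2}\ip{d\varphi}{d\psi}
 =\int_\Sigma r^{-2}\bigl(\ip{\bE'}{d\psi}+\ip{\bF'}\psi\bigr),
\end{equation}
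where $\abs{\bE'}_1\le Cr^{-1}$ and $\abs{\bF'}_0\le Cr^{-2}$. For invariant $\varphi$, averaging shows that it suffices to test with invariant $\psi$. By \eqref{eq:R3}, the equation is then
\[
 -\Div(\mathbf a\nabla\varphi)=-\Div\bE''+\bF''\qquad\text{in }\R^3,
\]
with axially symmetric data satisfying $\abs{\bE''}\le Cr^{-1}$ and $\abs{\bF''}\le Cr^{-2}$. The term $\bF''$ is the divergence of the field
\[
 \frac{(p,0)}{\rho^2}\int_0^\rho\bF''(\rho',t)\,\rho'\,d\rho' .
\]
Since $r^2=\abs\zeta+2\rho^2$, this field has length at most $C\rho^{-1}\log(1+2\rho^2/\abs\zeta)\le Cr^{-1}\log r$.

Let $\alpha>0$ be the De Giorgi--Nash H\"older exponent for the ellipticity constants of $\mathbf a$ \cite[Chapter~8]{GT}. Fix $0<\epsilon<\min\{\alpha,1/16\}$. The equation now reads
\[
 \Div(\mathbf a\nabla\varphi)=\Div\mathbf K,\qquad \abs{\mathbf K}\le C\rho^{\epsilon-1},
\]
and $\norm{\mathbf K}_{L^2(B_R)}\le CR^{1/2+\epsilon}$.

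Let $\mathbf K_0$ be the restriction of $\mathbf K$ to $B_1$. For $j\ge1$, let $\mathbf K_j$ be its restriction to $B_{2^j}\setminus B_{2^{j-1}}$. Let $\varphi_j$ be the finite energy solution with source $\mathbf K_j$ that lies in $L^6$. It is axially symmetric by uniqueness, and
\[
 \norm{\varphi_j}_6\le C\norm{\nabla\varphi_j}_2\le C2^{j(1/2+\epsilon)} .
\]
For $j\ge1$ it solves the homogeneous equation in $B_{2^{j-1}}$. Hence, for $\abs q\le2^{j-2}$,
\[
 \abs{\varphi_j(0)}\le C2^{j\epsilon},\qquad
 \abs{\varphi_j(q)-\varphi_j(0)}\le C2^{j\epsilon}\bigl(2^{-j}\abs q\bigr)^\alpha .
\]
By these bounds and the Caccioppoli inequality, the series
\[
 \varphi=\varphi_0+\sum_{j\ge1}\bigl(\varphi_j-\varphi_j(0)\bigr)
\]
converges in $H^1_{\mathrm{loc}}$ to a solution, which depends linearly on the data. Summing separately over $2^{j-2}\le R$ and $2^{j-2}>R$ gives
\[
 \norm\varphi_{L^6(B_R)}\le CR^{1/2+\epsilon}\qquad(R\ge1).
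\]

Return to $\Sigma$, and consider the ball of radius $\kappa r$ about a point $s$, where $r=r(s)$. Its volume is comparable to $r^5$, and $\abs q\le Cr^2$ on it. The mean of $\abs\varphi^6$ over this ball is therefore at most
\[
 Cr^{-5}\cdot r^2\cdot r^{6+12\epsilon}\le C(r^{5/8})^6 .
\]
After rescaling the ball to unit size, \eqref{eq:phi} has uniformly smooth coefficients. Its divergence-form source has $C^{0,1/2}$ norm at most $Cr^{1/2}$, and its other source is bounded by $C$. The interior $C^{1,1/2}$ estimate \cite[Chapter~8]{GT} gives
\[
 \abs\varphi+r\abs{d\varphi}\le Cr^{5/8}.
\]
Schauder's estimate on balls of radius comparable to one, applied to $\varphi-\varphi(s)$, then gives $\abs{d\varphi}_1\le Cr^{-3/8}$. Thus $V=\varphi/r$ satisfies $\abs{\bj V}_1\le Cr^{-11/8}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
We first invert $\mathbf L=L_0+2\Pi$. By Lemma~\ref{lem:coercive} it is coercive on $H^1$. Let $\phi$ be a Lipschitz function with $\abs{d\phi}\le4b$. The kernel of $\Pi$ decays exponentially, so $e^\phi\Pi e^{-\phi}-\Pi$ has norm at most $Cb$ on $L^2$. If $e^\phi\xi\in H^1$, it follows that
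\[
 (\mathbf L\xi,e^{2\phi}\xi)\ge(\mathbf Le^\phi\xi,e^\phi\xi)-Cb\norm{e^\phi\xi}_2^2 .
\]
For small $b$ this yields
\begin{equation}\label{eq:agmon}
 \norm{e^\phi\xi}_{H^1}\le C\norm{e^\phi\mathbf L\xi}_2 .
\end{equation}

Take $\phi=-4b\abs{x-x_0}$. For large $\Lambda$, the weight $\varpi=\varrho^{-2}e^{-b\sd}$ satisfies $\varpi(x)\le\varpi(x_0)e^{2b\abs{x-x_0}}$. If $\mathbf L\xi=f$, then \eqref{eq:agmon} gives
\[
 \norm\xi_{H^1(B_2(x_0))}\le C\varpi(x_0)\norm f_{(0)} .
\]
This proves uniqueness. Existence follows by solving for compactly supported truncations of $f$ and passing to the limit.

The projection $\Pi$ is bounded on the local $L^p$ and H\"older spaces weighted by $\varpi$. Applying interior $L^p$ estimates finitely many times to $L_0\xi=f-2\Pi\xi$, and then Schauder's estimate, we obtain $\norm\xi_{(2)}\le C\norm f_{(0)}$.

Since $L_*$ commutes with $\Pi_*$, the comparison \eqref{eq:freeze} gives
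\[
 \norm{(L_0\Pi-\Pi L_0)\xi}_{(0)}\le C\Lambda^{-1/2}\norm\xi_{(2)} .
\]
Consequently, for large $\Lambda$, the operator
\[
 \mathbf L-(1-\Pi)L_0\Pi-\Pi L_0(1-\Pi)
\]
is also invertible, with a uniform bound. It commutes with $\Pi$, and on the kernel of $\Pi$ it equals $(1-\Pi)L_0$.
\end{proof}

\end{document}
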